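\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Scal}{\mathrm{Scal}}
\newcommand{\AVR}{\mathrm{AVR}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\D}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}

\title[Michael--Simon inequalities and Ricci curvature]{Michael--Simon inequalities under a lower Ricci bound on K\"ahler and almost Euclidean manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

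\begin{document}

\begin{abstract}
We prove the $L^1$ Michael--Simon inequality for all compact hypersurfaces of a complete manifold with non-negative Ricci curvature and Euclidean volume growth in two cases: when the manifold is K\"ahler, and, in every dimension, when its asymptotic volume ratio is close to one. In the first case the constant depends on the volume ratio through the optimal power. The second case has a local version, which is the Hoffman--Spruck inequality for hypersurfaces with no assumption on sectional curvature or injectivity radius.

The vector fields used to test the first variation of area are the currents of solutions to a nonlinear Dirac equation. The nonlinearity keeps the solutions bounded. The error it produces in the Weitzenb\"ock formula is cancelled by the Bochner formula for the current.
\end{abstract}

\maketitle

\section{Introduction}

The theorem of Michael and Simon \cite{MS} and of Allard \cite{All} says that a compact $n$-dimensional submanifold $\Sigma$ of Euclidean space, $n\ge2$, satisfies
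\begin{equation}\label{e:MS}
\Big(\int_\Sigma h^{\frac n{n-1}}\Big)^{\frac{n-1}n}\le C\Big(\int_\Sigma\big(|\nabla^\Sigma h|+h|H|\big)+\int_{\partial\Sigma}h\Big)
\end{equation}
for all smooth $h\ge0$. Here $H$ is the trace of the second fundamental form, and $C$ does not depend on $\Sigma$. The choice $h\equiv1$ gives
\begin{equation}\label{e:isop}
|\Sigma|^{\frac{n-1}n}\le C\Big(|\partial\Sigma|+\int_\Sigma|H|\Big).
\end{equation}
Conversely, if \eqref{e:isop} holds on all smooth compact domains of $\Sigma$, then \eqref{e:MS} holds with the same constant: one cuts $h$ off near $\partial\Sigma$, applies \eqref{e:isop} to its superlevel sets and uses the coarea formula. It will therefore be enough to prove \eqref{e:isop}.

The extensions of \eqref{e:MS} to a curved ambient space $M$ have relied on more than the Ricci tensor. Hoffman and Spruck \cite{HS} adapted the monotonicity formula under an upper bound on the sectional curvature and a lower bound on the injectivity radius. Brendle \cite{Br2}, extending the ABP method of \cite{Br1}, treated complete $N$-dimensional manifolds with non-negative sectional curvature and
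\[
\AVR(M):=\lim_{r\to\infty}\frac{\vol B_r(o)}{\omega_Nr^N}>0,
\]
where $\omega_N$ is the volume of the unit ball of $\mathbb R^N$. His hypothesis was relaxed to intermediate Ricci curvatures in \cite{MW,Wa,KLR}. Some negative sectional curvature was allowed by Dong, Lin and Lu \cite{DLL}, at the price of a lower order term. Impera, Pigola, Rimoldi and Veronelli \cite{IPRV} obtained \eqref{e:MS} outside a large ball when the sectional curvature is non-negative outside a compact set.

For domains of $M$, on the other hand, the isoperimetric inequality needs only $\Ric\ge0$ and $\AVR>0$. These assumptions do not suffice in codimension two, since the Eguchi--Hanson space contains a minimal two-sphere. This leaves the question whether they imply \eqref{e:MS} for hypersurfaces.

Two results come close. Benatti, Fogagnolo and Mazzieri \cite{BFM} proved a sharp form of \eqref{e:isop} for boundaries, with $|\Sigma|$ replaced by the perimeter of the outward minimizing hull, which can be much smaller. Very recently Deng \cite{De} proved that closed embedded hypersurfaces of dimension $n\ge3$ satisfy
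\begin{equation}\label{e:Deng}
\Big(\int_\Sigma h^{\frac{2n}{n-2}}\Big)^{\frac{n-2}n}\le C(n)\,\AVR(M)^{-\frac2n}\int_\Sigma\big(|\nabla^\Sigma h|^2+h^2|H|^2\big).
\end{equation}
He applies the Bochner formula to a potential of the area measure, and uses the fact that the second fundamental form cancels between the two sides of $\Sigma$. Inequality \eqref{e:Deng} is a consequence of \eqref{e:MS}, but it gives no isoperimetric inequality on $\Sigma$. Sobolev inequalities under a Ricci bound have also been obtained by Ding \cite{Di} in the area-minimizing setting.

We answer the question for two classes of manifolds. Hypersurfaces are always smooth and immersed. They may be one-sided and may have boundary.

\begin{theorem}\label{th:kahler}
Let $(M^{n+1},g)$, $n\ge3$, be a complete K\"ahler manifold with $\Ric\ge0$ and $\theta:=\AVR(M)>0$. Then every compact real hypersurface of $M$ satisfies \eqref{e:MS} with $C=C(n)\,\theta^{-1/n}$.
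\end{theorem}

The power of $\theta$ cannot be improved; see Remark \ref{rmk:sharp}. If the volume ratio is close to one, no complex structure is needed.

\begin{theorem}\label{th:almost}
For every $n\ge2$ there is $\delta=\delta(n)>0$ with the following property. If $(M^{n+1},g)$ is a complete Riemannian manifold with $\Ric\ge0$ and $\AVR(M)\ge1-\delta$, then every compact hypersurface of $M$ satisfies \eqref{e:MS} with $C=C(n)$.
\end{theorem}

By the Bishop--Gromov inequality, Theorem \ref{th:almost} follows from the next statement by taking $r_0$ large.

\begin{theorem}\label{th:local}
For every $n\ge2$ there is $\delta=\delta(n)>0$ with the following property. Let $\Sigma$ be a compact hypersurface of a complete Riemannian manifold $(M^{n+1},g)$, and let $r_0>0$. Suppose that $|\Sigma|\le\delta r_0^n$ and that, for every $p\in\Sigma$,
\[
\Ric\ge-\delta r_0^{-2}\ \text{ on }B_{r_0}(p),\qquad \vol B_r(p)\ge(1-\delta)\,\omega_{n+1}r^{n+1}\ \text{ for }r\le r_0 .
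\]
Then \eqref{e:MS} holds with $C=C(n)$.
\end{theorem}

For minimal hypersurfaces we obtain the following, with no assumption of stability, properness or area growth.

\begin{corollary}
Let $M$ be as in Theorem \ref{th:kahler} or \ref{th:almost}, and let $C$ be the corresponding constant. Then $|\Omega|^{(n-1)/n}\le C|\partial\Omega|$ for every smooth compact domain $\Omega$ in a minimal hypersurface of $M$.
\end{corollary}

We do not settle the case of a non-K\"ahler manifold whose volume ratio is far from one. Remark \ref{rmk:open} explains where the argument stops.

\medskip
The proofs have two ingredients. The first is a source of bounded vector fields. Thicken $\Sigma$ to a non-negative symmetric tensor $k$ which approximates $\nu\otimes\nu\,dA$, where $\nu$ is a unit normal. If $(M,g,k)$ is regarded as an initial data set in general relativity, its momentum density $\dv((\tr k)g-k)$ is the first variation of $\Sigma$. Witten's proof of the positive energy theorem \cite{Wi} solves a linear Dirac equation $\D\psi=(\tr k)\psi$ and pairs this density with a vector field $X$ that is quadratic in $\psi$. Since we control the first variation only in $L^1$, we need $X$ to be bounded, and the linear equation gives no such bound. Up to lower order terms, we solve instead
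\[
\D\psi=\frac{\tr k}{1-|\psi|^2}\,\psi ,
\]
which forces $|\psi|<1$. The Weitzenb\"ock formula now contains the first variation of a tensor with the uncontrolled weight $(1-|\psi|^2)^{-1}$. The main observation of this paper, Lemma \ref{lem:pointwise}, is that subtracting the Bochner formula for $X$ multiplies this tensor by exactly $1-|\psi|^2$. The remaining gradient terms keep their sign. So do the curvature terms when $\Ric\ge0$, both for spinors and for $(0,*)$-forms on a K\"ahler manifold.

The outcome is that, off a set of small capacity, the area of $\Sigma$ in balls of radius $\rho$ is at most $t\rho^n$. The second ingredient is a summation over the levels $t$. It is direct in the K\"ahler case. In the almost Euclidean case each scale contributes a small error, which we absorb by a covering argument of good-$\lambda$ type.

\medskip
Section \ref{sec:prelim} collects what we need on Dirac bundles, on the thickening of hypersurfaces and on harmonic charts. The nonlinear equation is studied in Section \ref{sec:dirac}. Theorems \ref{th:kahler} and \ref{th:local} are proved in Sections \ref{sec:kahler} and \ref{sec:almost}.

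\section{Geometric preliminaries}\label{sec:prelim}

From now on $N=n+1\ge3$, and $C,c$ are positive constants which depend only on $n$ unless otherwise stated. Given a compact hypersurface $\Sigma$, we denote by $\mu$ the push-forward to $M$ of its area measure. We denote by $\gamma$ the push-forward of $|H|\,dA$ plus the area measure of $\partial\Sigma$. Thus \eqref{e:isop} reads $\mu(M)^{(n-1)/n}\le C\gamma(M)$.

\subsection{Dirac bundles}
A \emph{graded Dirac bundle} over $(M^N,g)$ is a real vector bundle with a metric, a metric connection, a parallel skew-symmetric Clifford multiplication $\mathrm{cl}$, and a parallel symmetric involution $\beta$ which anticommutes with $\mathrm{cl}$. Its Dirac operator satisfies $D^2=\nabla^*\nabla+\cR$ for a symmetric endomorphism $\cR$, and it is essentially self-adjoint if $M$ is complete; see \cite[II.5, II.8]{LM}. A section is \emph{even} if it is fixed by $\beta$.

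In a local orthonormal frame $e_1,\dots,e_N$, put $\sigma_i=\mathrm{cl}(e_i)\beta$. Then $\sigma_1,\dots,\sigma_N,\beta$ are anticommuting symmetric involutions. Hence, for every $\psi$,
\begin{equation}\label{e:orth}
\sigma_1\psi,\ \dots,\ \sigma_N\psi,\ \beta\psi\quad\text{are mutually orthogonal and have length }|\psi|.
\end{equation}
The operator $\D=\sum_i\sigma_i\nabla_i=D\beta$ is skew-symmetric, and $\D^2=\Delta-\cR$ with $\Delta=-\nabla^*\nabla$. To a section $\psi$ we associate
\[
q=|\psi|^2,\qquad s=\langle\beta\psi,\psi\rangle,\qquad X=\sum_i\langle\sigma_i\psi,\psi\rangle e_i,\qquad \cK=4\langle\cR\psi,\psi\rangle-\Ric(X,X).
\]
Note that $|s|\le q$, $|X|\le q$ and $\dv X=2\langle\D\psi,\psi\rangle$. If $\psi$ is even, then $X=0$ and $s=q$.

\begin{lemma}\label{lem:curv}
Let $\psi$ be a section with $q\le1$.
\begin{enumerate}
\item If $M$ is K\"ahler with $\Ric\ge0$ and the bundle is $\Lambda^{0,*}T^*M$, graded by parity, then $\cR\ge0$ and $\cK\ge0$.
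\item If $M$ is spin and the bundle is a graded spinor bundle, then $\cK\ge-N\delta$ at every point where $\Ric\ge-\delta$, $\delta\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We use the real part of the Hermitian metric. Here $D=\sqrt2(\bar\partial+\bar\partial^*)$, and $D^2$ is the Hodge Laplacian. The curvature operator of a K\"ahler metric vanishes on $\Lambda^{0,2}$, so $\cR$ is the Ricci tensor extended as a derivation. Split the tangent space into orthogonal complex lines $L_a$ on which $\Ric=r_ag$, with $r_a\ge0$. Let $\Pi_a$ be the orthogonal projection onto the forms divisible by the $(0,1)$-form of $L_a$. Then $\cR=\sum_ar_a\Pi_a$.

Clifford multiplication by a vector of $L_a$ exchanges the range and the kernel of $\Pi_a$, while $\beta$ preserves them. Therefore the component of $X$ in $L_a$ has length at most $2|\Pi_a\psi||\psi|$. It follows that $\Ric(X,X)\le4q\langle\cR\psi,\psi\rangle$.

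(2) By the Lichnerowicz formula, $4\cR=\Scal$. The tensor $\Ric+\delta g$ is non-negative, so it is bounded by its trace. Since $|X|^2\le q^2\le q$, we get $\Ric(X,X)\le(\Scal+N\delta)q$.
\end{proof}

We shall use the Weitzenb\"ock and Bochner formulas in divergence form. For sections $\alpha,\alpha'$, let $W(\alpha,\alpha')$ be the vector field with components
\begin{equation}\label{e:W}
W(\alpha,\alpha')_i=\langle\sigma_i\alpha,\D\alpha'\rangle-\langle\alpha,\nabla_i\alpha'\rangle=\sum_{j\ne i}\langle\alpha,\sigma_i\sigma_j\nabla_j\alpha'\rangle ,
\end{equation}
and let $Z=(\dv X)X-\nabla_XX$. Then
\[
\dv W(\psi,\psi)=|\D\psi|^2-|\nabla\psi|^2-\langle\cR\psi,\psi\rangle,\qquad \dv Z=(\dv X)^2-\tr\big((\nabla X)^2\big)-\Ric(X,X).
\]
Consequently
\begin{equation}\label{e:Phi}
\Phi:=4|\D\psi|^2-4|\nabla\psi|^2-(\dv X)^2+\tr\big((\nabla X)^2\big)=\dv\big(4W(\psi,\psi)-Z\big)+\cK .
\end{equation}
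The difference $W(\alpha,\alpha')-W(\alpha',\alpha)$ is the divergence of the skew tensor with entries $\langle\alpha,\sigma_i\sigma_j\alpha'\rangle$, $i\ne j$. Hence
\begin{equation}\label{e:sym}
\int\langle\nabla\eta,W(\alpha,\alpha')\rangle=\int\langle\nabla\eta,W(\alpha',\alpha)\rangle\qquad\text{for all }\eta\in C_c^\infty(M).
\end{equation}

\subsection{Thickening a hypersurface}
For a symmetric two-tensor $k$ we write $T_k=(\tr k)g-k$.

\begin{lemma}\label{lem:thick}
Let $\Sigma$ be a compact hypersurface and let $h\ge0$ be smooth on $\Sigma$. There are smooth symmetric tensors $k_j\ge0$ on $M$, with compact supports contained in shrinking neighborhoods of the image of $\spt h$, such that
\[
\limsup_{j\to\infty}\int_M|\dv T_{k_j}|\le\int_\Sigma\big(|\nabla^\Sigma h|+h|H|\big)+\int_{\partial\Sigma}h .
\]
Moreover, if $w_j\rightharpoonup w$ weakly in $H^1_{\rm loc}(M)$, then $\int_Mw_j\tr k_j\to\int_\Sigma wh$, where $w$ is restricted to $\Sigma$ in the sense of traces.
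\end{lemma}

\begin{proof}
Multiplying $h$ by cut-off functions of the distance from $\partial\Sigma$, we find $0\le h_j\le h$ which vanish near $\partial\Sigma$ and converge to $h$ in the interior, with
\[
\limsup_j\int_\Sigma|\nabla^\Sigma h_j|\le\int_\Sigma|\nabla^\Sigma h|+\int_{\partial\Sigma}h .
\]
Near the zero section, the normal exponential map is a local diffeomorphism and pulls $g$ back to $dz^2+g_z$. Let $\varrho_j(z)$ be an even mollifier and set $k=h_j\varrho_j\,dz^2$. This does not depend on the sign of the normal coordinate $z$. We have
\[
T_k=h_j\varrho_j\,g_z,\qquad \dv T_k=\varrho_j\,(\nabla^{g_z}h_j-h_jH_z\,\partial_z),
\]
where $H_z=\dv\partial_z$. Let $k_j$ be the tensor on $M$ obtained by summing $k$ over the preimages of each point. The first claim holds if the supports of the $\varrho_j$ shrink fast enough.

For the second claim, the restrictions of $w_j$ to the parallel hypersurface at height $z$ and to $\Sigma$ differ by $O(|z|^{1/2})$ in $L^2(\Sigma)$, uniformly in $j$. It remains to recall that the trace operator from $H^1$ to $L^2(\Sigma)$ is compact.
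\end{proof}

\subsection{Harmonic charts}
The following statement is used only in Section \ref{sec:almost}. It combines three results. A ball of almost maximal volume is Gromov--Hausdorff close to a Euclidean ball \cite{Co}. Such a ball carries a harmonic splitting map \cite{CC}. This map is a bi-H\"older diffeomorphism onto its image, by the canonical Reifenberg theorem of Cheeger, Jiang and Naber \cite[Theorem 7.10]{CJN}.

\begin{theorem}\label{th:chart}
For every $\tau\in(0,1)$ there is $\delta=\delta(N,\tau)\in(0,\tau)$ such that the following holds. Let $M^N$ be complete, with
\begin{equation}\label{e:pinch}
\Ric\ge-\delta\ \text{ on }B_{100}(p),\qquad \vol B_{100}(p)\ge(1-\delta)\,\omega_N100^N .
\end{equation}
Then there is a harmonic map $u:B_{10}(p)\to\mathbb R^N$ which is a diffeomorphism onto its image and satisfies $u(p)=0$, $|\nabla u|\le C$, $\big||u|-\dist(p,\cdot)\big|\le\frac12$ and
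\[
\int_{B_{10}(p)}\big(|\nabla^2u|+|\nabla^2u|^2+|G-I|\big)\le\tau,\qquad G_{ab}=\langle\nabla u_a,\nabla u_b\rangle .
\]
\end{theorem}

Under \eqref{e:pinch}, a ball of radius $\rho\le4$ centered at $y\in B_1(p)$ has volume comparable to $\rho^N$ and supports a uniform Poincar\'e inequality \cite{Bu}. Integrating the Bochner formula for $u$ against the cut-off functions of \cite{CC} gives $\int_{B_{2\rho}(y)}|\nabla^2u|^2\le C\rho^{N-2}$ for $\rho\le1$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{e:morrey}
\int_{B_{2\rho}(y)}|\nabla^2u|\le C\rho^n,\qquad y\in B_1(p),\ \rho\le1 .
\end{equation}

\section{Bounded solutions of a nonlinear Dirac equation}\label{sec:dirac}

We start with the pointwise inequality on which both proofs rest. The connection that appears in its proof is the one used by Witten.

\begin{lemma}\label{lem:pointwise}
Let $\psi$ be a $C^1$ section of a graded Dirac bundle with $q\le1$, and let $\kappa\ge0$ be a symmetric two-tensor. Set $m=\tr\kappa$ and $\chi=\D\psi-m\psi$. Then
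\[
\Phi\le4(1-q)\langle T_\kappa,\nabla X\rangle+4|\chi|^2-|\nabla s|^2 .
\]
\end{lemma}

\begin{proof}
Put $\xi_i=\nabla_i\psi-\sum_j\kappa_{ij}\sigma_j\psi$ and $B_{ij}=\langle\xi_i,\sigma_j\psi\rangle$. Since $\kappa$ is symmetric, $\sum_i\sigma_i\xi_i=\chi$, and so $\tr B=\langle\chi,\psi\rangle$. By \eqref{e:orth},
\[
\nabla_iX_j=2(q\kappa_{ij}+B_{ij}),\qquad \nabla_is=2\langle\xi_i,\beta\psi\rangle .
\]
The four terms of $\Phi/4$ are therefore given by
\begin{align*}
|\D\psi|^2&=qm^2+2m\tr B+|\chi|^2,&\tfrac14(\dv X)^2&=q^2m^2+2qm\tr B+(\tr B)^2,\\
|\nabla\psi|^2&=q|\kappa|^2+2\langle\kappa,B\rangle+|\xi|^2,&\tfrac14\tr\big((\nabla X)^2\big)&=q^2|\kappa|^2+2q\langle\kappa,B\rangle+\tr(B^2).
\end{align*}
We also have $\langle T_\kappa,\nabla X\rangle=2q(m^2-|\kappa|^2)+2(m\tr B-\langle\kappa,B\rangle)$. Combining these identities,
\[
\tfrac14\Phi=(1-q)\langle T_\kappa,\nabla X\rangle+|\chi|^2-q(1-q)(m^2-|\kappa|^2)-(\tr B)^2-\big(|\xi|^2-\tr(B^2)\big).
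\]
As $\kappa\ge0$, we have $m^2\ge|\kappa|^2$. Finally, \eqref{e:orth} and Bessel's inequality give
\[
\tr(B^2)+\tfrac14|\nabla s|^2\le|B|^2+\tfrac14|\nabla s|^2\le q|\xi|^2\le|\xi|^2 .\qedhere
\]
\end{proof}

For the rest of the section, $M$ is complete, connected and of infinite volume, and it carries a graded Dirac bundle with $\cR$ bounded from below. We fix a smooth even section $\psi_0$ with $|\psi_0|\le\frac14$, which is either parallel or compactly supported. We also fix a smooth, compactly supported symmetric tensor $k\ge0$ and a number $\lambda>0$.

\begin{lemma}\label{lem:exist}
There is a section $\psi=\psi_0+\phi$, with $\phi\in H^1(M)\cap W^{2,p}_{\rm loc}$ for all $p<\infty$ and $\sup q<1$, such that
\begin{equation}\label{e:dirac}
\D\phi=m\psi+\lambda\phi,\qquad m=\frac{\tr k+\lambda(q-\frac14)_+}{1-q}.
\end{equation}
Moreover,
\begin{equation}\label{e:apriori}
\lambda\int|\phi|^2\le\int\tr k,\qquad\int m\le2\int\tr k .
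\end{equation}
\end{lemma}

\begin{proof}
Let $q_1\in(\frac12,1)$, and replace $q$ by $\min\{q,q_1\}$ in the definition of $m$. Then $m$ is a bounded, non-negative, non-decreasing function of $q$. In each fiber, $F(\phi)=m\psi$ is thus the gradient of a convex function, and it has a Lipschitz constant $L$ independent of the point. Hence $\phi\mapsto L\phi-F(\phi)$ is $L$-Lipschitz. Also, $F(0)$ has compact support. The closure of $\D$ is skew-adjoint on $L^2$, so
\[
\phi\longmapsto(L+\lambda-\D)^{-1}\big(L\phi-F(\phi)\big)
\]
is a contraction of $L^2$. Its fixed point solves the truncated equation. It belongs to $H^1$ because $\cR$ is bounded from below, and to $W^{2,p}_{\rm loc}$ by elliptic regularity.

We claim that $q\le q_1$ if $q_1$ is close to $1$. Write the equation as $\D\psi=(m+\lambda)\psi+f$, where $f=\D\psi_0-\lambda\psi_0$. Both $f$ and $\D f$ are bounded. On the open set $\{q>q_1\}$ the function $m$ is smooth, and
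\[
m\ge\frac\lambda{4(1-q_1)},\qquad|\nabla m|\le\frac A{1-q_1}.
\]
Here and below, $A$ depends on the data but not on $q_1$. On this set,
\[
\Delta\psi=\cR\psi+\sum_i(\nabla_im)\sigma_i\psi+(m+\lambda)^2\psi+(m+\lambda)f+\D f .
\]
Therefore, for $q_1$ close to $1$,
\[
|\psi|\,\Delta|\psi|\ge\langle\Delta\psi,\psi\rangle\ge q\Big((m+\lambda)^2-A(m+\lambda)-\frac A{1-q_1}\Big)\ge0 .
\]
Thus $(|\psi|-\sqrt{q_1})_+$ is subharmonic on $M$. It is bounded by $|\phi|\in L^2$, so it is constant by Yau's theorem \cite{Ya}, and then zero. This proves the claim and removes the truncation.

Since $\int\langle\D\phi,\phi\rangle=0$, we have
\[
\lambda\int|\phi|^2+\int m\langle\psi,\psi-\psi_0\rangle=0 .
\]
Where $q\ge\frac14$, we have $\langle\psi,\psi-\psi_0\rangle\ge\frac18$. Where $q<\frac14$, we have $\langle\psi,\psi-\psi_0\rangle\ge-\frac1{64}$ and $m\le\frac43\tr k$. Hence $\lambda\int|\phi|^2+\frac18\int_{\{q\ge1/4\}}m\le\frac1{48}\int\tr k$, and \eqref{e:apriori} follows.
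\end{proof}

For this solution we set
\begin{equation}\label{e:v}
\chi=\D\psi-m\psi=\lambda\phi+\D\psi_0,\qquad v=\min\{1,|1-16s|\}.
\end{equation}
Because $\psi_0$ is even and $|\psi|<1$,
\begin{equation}\label{e:small}
|\phi|\le2,\qquad|X|\le\min\{1,2|\phi|\},\qquad\big|s-|\psi_0|^2\big|\le2|\phi|,\qquad(q-\tfrac14)_+\le\min\{1,|\phi|\}.
\end{equation}
We also record that
\begin{equation}\label{e:divX}
\dv X=2mq+2\langle\chi,\psi\rangle .
\end{equation}

\begin{proposition}\label{prop:main}
Let $\eta\in C_c^\infty(M)$ satisfy $0\le\eta\le1$ and $\eta=1$ on $\spt k$. Then
\begin{equation}\label{e:energy}
\begin{split}
\int\eta\big(|\nabla s|^2+\cK\big)\le{}&4\int|\dv T_k|+C\lambda\int\tr k+C\int\big(\eta|\nabla\psi_0|^2+|\nabla\eta||\nabla\psi_0|\big)\\
&+\int\langle\nabla\eta,4W(\phi,\phi)-Z\rangle .
\end{split}
\end{equation}
Moreover, every compactly supported Lipschitz function $f\ge0$ satisfies
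\begin{equation}\label{e:growth}
\int f(1-v)\tr k\le8\int|\nabla f|+C\int f\big(\lambda+|\nabla\psi_0|\big).
\end{equation}
\end{proposition}

\begin{proof}
We apply Lemma \ref{lem:pointwise} with
\[
\kappa=\frac{k+\frac\lambda N(q-\frac14)_+\,g}{1-q},\qquad\text{so that}\quad\tr\kappa=m,\quad(1-q)T_\kappa=T_k+\tfrac nN\lambda(q-\tfrac14)_+\,g .
\]
Multiply by $\eta$, integrate and use \eqref{e:Phi}. This gives
\[
\int\eta\big(|\nabla s|^2+\cK\big)\le4\int\langle T_k,\nabla X\rangle+4\int\eta\Big(\lambda(q-\tfrac14)_+|\dv X|+|\chi|^2\Big)+\int\langle\nabla\eta,4W(\psi,\psi)-Z\rangle .
\]
The first integral on the right equals $-\int\langle\dv T_k,X\rangle$, and $|X|\le1$. By \eqref{e:small} and \eqref{e:divX}, the second is at most
\[
C\int\big(\lambda m+\lambda^2|\phi|^2+\eta|\nabla\psi_0|^2\big),
\]
to which we apply \eqref{e:apriori}. In the third, \eqref{e:sym} lets us replace $W(\psi,\psi)$ by $W(\phi,\phi)+W(2\phi+\psi_0,\psi_0)$, and the last field is bounded by $C|\nabla\psi_0|$. This proves \eqref{e:energy}.

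For \eqref{e:growth}, observe that $1-v\le16|s|\le16q$ and $\tr k\le m$. By \eqref{e:divX},
\[
(1-v)\tr k\le8\dv X+16|\chi| .
\]
Multiply by $f$ and integrate by parts.
\end{proof}

\section{K\"ahler manifolds with non-negative Ricci curvature}\label{sec:kahler}

We now prove Theorem \ref{th:kahler}. The isoperimetric inequality of $M$ \cite{Br2} implies
\begin{equation}\label{e:sob}
\|f\|_{L^{2N/(N-2)}}\le C\theta^{-1/N}\|\nabla f\|_{L^2},\qquad f\in C_c^\infty(M).
\end{equation}
Let $\dot H^1$ be the completion of $C_c^\infty(M)$ in the norm $\|\nabla f\|_{L^2}$. By \eqref{e:sob} it embeds continuously in $H^1_{\rm loc}(M)$.

\begin{proposition}\label{prop:kahler}
For every $\epsilon>0$ there is $v\in\dot H^1$, with $0\le v\le1$, such that
\begin{equation}\label{e:kahler}
\int_M|\nabla v|^2\le C\epsilon\,\gamma(M),\qquad\epsilon\int_\Sigma f(1-v)\le8\int_M|\nabla f|
\end{equation}
for all compactly supported Lipschitz functions $f\ge0$ on $M$.
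\end{proposition}

\begin{proof}
We use the bundle $\Lambda^{0,*}T^*M$, and take as $\psi_0$ the constant function $\frac14$, which is even and parallel. Let $k_j$ be given by Lemma \ref{lem:thick} with $h\equiv1$. Solve \eqref{e:dirac} with $k=\epsilon k_j$ and $\lambda=1/j$, and let $v_j$ be the function in \eqref{e:v}. By \eqref{e:small}, $v_j\in H^1(M)\subset\dot H^1$.

The fields $W(\phi,\phi)$ and $Z$ are bounded by $C|\phi||\nabla\phi|$, which is integrable. We may therefore let $\eta\uparrow1$ in \eqref{e:energy}, with $\sup|\nabla\eta|\to0$. Since $\cK\ge0$ by Lemma \ref{lem:curv}, we find
\[
\int|\nabla v_j|^2\le C\epsilon\int|\dv T_{k_j}|+\frac{C\epsilon}j\int\tr k_j .
\]
A subsequence of $v_j$ converges weakly in $\dot H^1$. By Lemma \ref{lem:thick} and \eqref{e:growth}, its limit satisfies \eqref{e:kahler}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:kahler}]
For $i\ge0$ let $\epsilon_i=2^{5-i}$, and let $w_i$ be the function given by Proposition \ref{prop:kahler} with $\epsilon=\epsilon_i$.

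Take a smooth function $f_0\ge0$ supported in a small embedded piece of the interior of $\Sigma$. In normal coordinates, test \eqref{e:kahler} with $f=f_0\cdot(1-|z|/\rho)_+$. As $\rho\to0$, we have $\int_M|\nabla f|\to2\int_\Sigma f_0$. Hence $32(1-w_0)\le16$, that is, $w_0\ge\frac12$ almost everywhere on $\Sigma$.

On the other hand, $w_i\to0$ in $\dot H^1$, and so in $L^2(\Sigma)$. It follows that, up to a null set, $\Sigma$ is covered by the sets
\[
\Sigma_i=\{w_i\ge\tfrac12>w_{i+1}\},\qquad i\ge0 .
\]

Let $p=\frac{2n}{n-1}$, so that $2(p-1)=\frac{2N}{N-2}$ and $\frac{p-1}N=\frac1{n-1}$. For $f\in C_c^\infty(M)$, inequalities \eqref{e:kahler} and \eqref{e:sob} give
\[
\epsilon_{i+1}\int_\Sigma|f|^p(1-w_{i+1})\le8p\int_M|f|^{p-1}|\nabla f|\le C\theta^{-\frac1{n-1}}\|\nabla f\|_{L^2}^p .
\]
By density and Fatou's lemma we may take $f=w_i$. We obtain
\[
|\Sigma_i|\le C\theta^{-\frac1{n-1}}\,\epsilon_i^{\frac1{n-1}}\,\gamma(M)^{\frac n{n-1}} .
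\]
Summing over $i$ yields \eqref{e:isop} with constant $C\theta^{-1/n}$.
\end{proof}

\begin{remark}\label{rmk:sharp}{\rm
Let $\Gamma$ be a smooth surface of non-negative curvature which is a cone of angle $2\pi\theta$ outside a compact set. For odd $n\ge3$, the product $M=\mathbb R^{n-1}\times\Gamma$ is K\"ahler and has $\AVR(M)=\theta$. The hypersurface $\mathbb R^{n-2}\times\Gamma$ is totally geodesic. On its large balls, the ratio $|\partial\Sigma|/|\Sigma|^{(n-1)/n}$ tends to $n(\theta\omega_n)^{1/n}$. So the constant of Theorem \ref{th:kahler} is optimal up to a dimensional factor.}
\end{remark}

\section{Hypersurfaces in ambient manifolds with almost Euclidean volume}\label{sec:almost}

We turn to Theorem \ref{th:local}. There is no longer a parallel section, and we use an almost parallel spinor on each ball instead.

\subsection{The estimate on a single ball}

\begin{proposition}\label{prop:local}
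Let $\tau\in(0,1)$ and let $\delta$ be as in Theorem \ref{th:chart}. Suppose that the metric $r^{-2}g$ satisfies \eqref{e:pinch} at $p$. Given $t>0$, set
\[
a=\tau+\frac{\mu(B_{6r}(p))+r\,\gamma(B_{6r}(p))}{t\,r^n}.
\]
Then there is a Borel set $E\subset B_r(p)$ such that:
\begin{enumerate}
\item $\mu\big((B_\rho(y)\cap B_r(p))\setminus E\big)\le t\rho^n$ for all $y\in B_r(p)$ and $\rho\le r$;
\item $E$ is covered by countably many balls whose radii satisfy $\sum_l\rho_l^n\le Ca^{\frac n{n-1}}r^n$.
\end{enumerate}
\end{proposition}

\begin{proof}
By scaling, we assume $r=1$.

\smallskip
\emph{Step 1: an almost parallel spinor.} Let $u$ be the chart of Theorem \ref{th:chart}, and write $U_b=\{|u|<b\}$. The set $U_9$ is relatively compact in $B_{10}(p)$, so $u$ identifies it with the Euclidean ball of radius $9$. Choose a metric on $\mathbb R^N$ which equals $g$ on $U_8$ and is Euclidean outside $U_9$. We apply Section \ref{sec:dirac} to this complete manifold. The constants of Proposition \ref{prop:main} are dimensional, so they do not depend on the extension.

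The Gram--Schmidt process turns $\nabla u_1,\dots,\nabla u_N$ into a global orthonormal frame. This frame defines a spin structure, and it trivializes the graded spinor bundle whose fiber is the Clifford algebra of $\mathbb R^N$. Let $\mathbf 1$ be the even section given by the unit of the algebra. On $U_8\cap\{|G-I|<\frac12\}$ the connection forms of the frame are bounded by $C|\nabla^2u|$, and hence so is $|\nabla\mathbf 1|$.

Fix a smooth function $\zeta$ of the matrix $G$, with values in $[0,1]$, supported in $\{|G-I|<\frac12\}$ and such that $\zeta(I)=1$. Set $\psi_0=\frac14\zeta(G)\mathbf 1$ on $U_7$, and cut it off inside $U_8$. On $U_7$ we have
\begin{equation}\label{e:psi0}
|\nabla\psi_0|\le C|\nabla^2u|,\qquad 0\le1-16|\psi_0|^2\le\min\{1,C|G-I|\} .
\end{equation}

\smallskip
\emph{Step 2: the energy estimate.} Let $h$ be a fixed cut-off function of $u$, equal to $1$ on $U_4$ and supported in $U_5\subset B_6(p)$. Let $k_j$ be the corresponding tensors from Lemma \ref{lem:thick}. Put $\epsilon=C_1/t$, where the dimensional constant $C_1$ will be chosen in Step 3. For large $j$, the tensor $k=\epsilon k_j$ is supported in $U_6$ and satisfies
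\[
\int\tr k+\int|\dv T_k|\le Ca .
\]
Solve \eqref{e:dirac} with this $k$ and $\lambda=1$. By \eqref{e:apriori} and \eqref{e:psi0},
\begin{equation}\label{e:allsmall}
\int|\phi|^2+\int m+\int_{U_7}|\chi|^2\le Ca .
\end{equation}

Let $\eta$ be a fixed cut-off function of $u$, equal to $1$ on $U_6$ and supported in $U_7$. Since $u$ is harmonic with bounded gradient,
\[
|\nabla\eta|+|\Delta\eta|\le C,\qquad|\nabla^2\eta|\le C(1+|\nabla^2u|).
\]
We estimate the last term of \eqref{e:energy}. From \eqref{e:W} and \eqref{e:dirac},
\[
\int\langle\nabla\eta,W(\phi,\phi)\rangle=\int\sum_i(\nabla_i\eta)\langle\sigma_i\phi,m\psi+\phi\rangle+\frac12\int|\phi|^2\Delta\eta\le Ca .
\]
An integration by parts gives
\[
\int\langle\nabla\eta,Z\rangle=2\int\langle\nabla\eta,X\rangle\dv X+\int\nabla^2\eta(X,X).
\]
By \eqref{e:small}, \eqref{e:divX} and \eqref{e:allsmall}, the absolute value of this expression is at most
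\[
C\int_{U_7}\big(m+|\phi||\chi|+|\phi|^2+|\nabla^2u|\big)\le Ca .
\]
On $U_7$ we also have $\cK\ge-N\tau$, by Lemma \ref{lem:curv}. Hence \eqref{e:energy} yields $\int_{U_6}|\nabla s|^2\le Ca$.

Let $v_j$ be the function in \eqref{e:v}. By \eqref{e:small}, $v_j\le32|\phi|+(1-16|\psi_0|^2)$. Together with \eqref{e:psi0} and \eqref{e:allsmall}, this shows that $\|v_j\|^2_{H^1(U_6)}\le Ca$. A subsequence converges weakly to a function $0\le v\le1$ with
\begin{equation}\label{e:vH1}
\int_{B_5(p)}\big(v^2+|\nabla v|^2\big)\le Ca .
\end{equation}

\smallskip
\emph{Step 3: the exceptional set.} Let $\bar v_i(y)$ be the mean of $v$ on $B_{2^{-i}}(y)$, and define
\[
E=\big\{y\in B_1(p):\ \limsup_{i\to\infty}\bar v_i(y)\ge\tfrac12\big\}.
\]
At $\mu$-almost every point of $B_1(p)$, these means converge to the trace of $v$.

For $y\in B_1(p)$ and $\rho\le1$, let $f$ be a cut-off function equal to $1$ on $B_\rho(y)$, supported in $B_{2\rho}(y)\subset U_4$, with $|\nabla f|\le2/\rho$. By \eqref{e:psi0} and \eqref{e:morrey}, the right-hand side of \eqref{e:growth} is at most $C\rho^n$. Passing to the limit with Lemma \ref{lem:thick}, we get
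\[
\frac\epsilon2\,\mu\big((B_\rho(y)\cap B_1(p))\setminus E\big)\le\epsilon\int_\Sigma f(1-v)\le C_2\rho^n ,
\]
where $C_2$ does not depend on $C_1$. The choice $C_1=2C_2$ gives (1).

To prove (2) we may assume that $a$ is smaller than a dimensional constant, since otherwise $B_1(p)$ is an admissible cover. For $y\in B_1(p)$, inequality \eqref{e:vH1} and the Poincar\'e inequality give
\begin{equation}\label{e:tele}
\bar v_0(y)^2\le Ca,\qquad|\bar v_{i+1}(y)-\bar v_i(y)|^2\le C\,2^{i(n-1)}\int_{B_{2^{-i}}(y)}|\nabla v|^2 .
\end{equation}
In particular, $\bar v_i(y)^2\le Ca\,2^{i(n-1)}$. So there is $i_0\ge0$ such that $\bar v_{i_0}\le\frac14$ on $B_1(p)$ and $R:=2^{-i_0}\le Ca^{1/(n-1)}$.

If $c$ is small enough, then for each $y\in E$ there is $\rho=2^{-i}\le R$ with
\[
\int_{B_\rho(y)}|\nabla v|^2\ge c\,\rho^n/R .
\]
Indeed, otherwise \eqref{e:tele} would give $\sum_{i\ge i_0}|\bar v_{i+1}(y)-\bar v_i(y)|\le C\sqrt c<\frac14$. By Vitali's covering lemma and \eqref{e:vH1}, the set $E$ is covered by balls with $\sum_l\rho_l^n\le CRa\le Ca^{n/(n-1)}$.
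\end{proof}

\subsection{Summation over the levels}

Let us say that a measure $\mu'$ has \emph{growth} $t$ if $\mu'(B_\rho(y))\le t\rho^n$ for every ball of $M$. We measure the area that must be discarded to achieve growth $t$ by
\[
\mathfrak m(t)=\inf\big\{\mu(M)-\mu'(M):\ 0\le\mu'\le\mu,\ \mu'\text{ has growth }t\big\}.
\]

\begin{proof}[Proof of Theorem \ref{th:local}]
The hypotheses pass to subdomains of $\Sigma$, so it suffices to prove \eqref{e:isop}. Set
\[
S=\sup_{t>0}\,t^{1/n}\,\mathfrak m(t).
\]
Since $\Sigma$ is smooth and compact, $\mathfrak m(t)=0$ for large $t$, and so $S<\infty$.

At $\mu$-almost every $y$ we have $\liminf_{\rho\to0}\rho^{-n}\mu(B_\rho(y))\ge\omega_n$. By differentiation of measures, a measure $\mu'\le\mu$ with growth $t_0:=\omega_n/2$ satisfies $\mu'\le\mu/2$. Hence
\begin{equation}\label{e:Slow}
S\ge\tfrac12\,t_0^{1/n}|\Sigma| .
\end{equation}
As $\mathfrak m\le|\Sigma|$, it follows that $t^{1/n}\mathfrak m(t)\le S/2$ for $t\le t_1:=4^{-n}t_0$.

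Let $K>1$ be a dimensional constant, to be fixed below. We claim that if $\delta$ is small in terms of $n$ and $K$, then for all $t\ge t_1$
\begin{equation}\label{e:good}
\mathfrak m(t)\le\mathfrak m(2^nt)+CK^{-\frac1{n-1}}\,\mathfrak m\Big(\frac t{2K}\Big)+C\Big(\frac{K|\Sigma|}t\Big)^{\frac1n}\gamma(M),
\end{equation}
with $C$ independent of $K$.

Consider the points $x\in M$ such that $\mu(B_r(x))\ge\frac tKr^n$ for some $r>0$. For each of them there is a largest such radius $r(x)$, and
\[
r(x)\le\bar r:=(K|\Sigma|/t)^{1/n}.
\]
By Vitali's lemma there are disjoint balls $B_i=B_{r_i}(x_i)$, with $r_i=r(x_i)$, such that each $B_{r(x)}(x)$ is contained in some $5B_i$ with $r(x)\le2r_i$. By construction,
\begin{equation}\label{e:stop}
\mu(bB_i)\le b^n\,\frac tK\,r_i^n\le b^n\mu(B_i)\qquad\text{for all }b>1 .
\end{equation}
A measure with growth $t/(2K)$ gives mass at most $\mu(B_i)/2$ to $B_i$. Since the balls are disjoint,
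\begin{equation}\label{e:sumB}
\sum_i\mu(B_i)\le2\,\mathfrak m\Big(\frac t{2K}\Big).
\end{equation}
Call the index $i$ \emph{good} if $r_i\,\gamma(40B_i)\le\mu(B_i)$, and \emph{bad} otherwise.

For a good index, choose $p_i\in\Sigma\cap B_i$. Then $5B_i\subset B_{6r_i}(p_i)$ and $B_{36r_i}(p_i)\subset40B_i$. We take $\delta$ smaller than the constant of Theorem \ref{th:chart} for $\tau=1/K$, and so small that $600(K\delta/t_1)^{1/n}\le1$. Then $600\,r_i\le r_0$, and Proposition \ref{prop:local} applies to $B_{6r_i}(p_i)$. By \eqref{e:stop} we have $a\le C/K$. Let $E_i$ be the resulting set. If $\mu'$ has growth $2^nt$, then
\begin{equation}\label{e:Egood}
\mu'(E_i)\le C\,t\,K^{-\frac n{n-1}}r_i^n\le CK^{-\frac1{n-1}}\mu(B_i).
\end{equation}

For a bad index, set $E_i=5B_i$. A second application of Vitali's lemma gives a set $J$ of bad indices such that the balls $40B_j$, $j\in J$, are disjoint, while the balls $200B_j$ cover all the bad $E_i$. By \eqref{e:stop},
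\begin{equation}\label{e:Ebad}
\mu\Big(\bigcup_{i\ \rm bad}E_i\Big)\le C\sum_{j\in J}\mu(B_j)\le C\sum_{j\in J}r_j\,\gamma(40B_j)\le C\,\bar r\,\gamma(M).
\end{equation}

Now let $\mu'\le\mu$ have growth $2^nt$, and let $\mu''$ be its restriction to the complement of $\bigcup_iE_i$. We check that $\mu''$ has growth $t$. Only balls with $\mu(B_\rho(y))>t\rho^n$ need to be considered. For such a ball $\rho\le r(y)$, so $B_\rho(y)\subset5B_i$ and $\rho\le2r_i$ for some $i$. If $i$ is bad, then $\mu''(B_\rho(y))=0$. If $i$ is good, then $\mu''(B_\rho(y))\le t\rho^n$ by Proposition \ref{prop:local}(1). Hence
\[
\mathfrak m(t)\le\mu(M)-\mu'(M)+\mu'\Big(\bigcup_iE_i\Big).
\]
Using \eqref{e:sumB}, \eqref{e:Egood} and \eqref{e:Ebad}, and taking the infimum over $\mu'$, we obtain \eqref{e:good}.

Multiplying \eqref{e:good} by $t^{1/n}$, we find for $t\ge t_1$ that
\[
t^{1/n}\mathfrak m(t)\le\Big(\frac12+CK^{\frac1n-\frac1{n-1}}\Big)S+C(K|\Sigma|)^{1/n}\gamma(M).
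\]
Fix $K=K(n)$ so that the coefficient of $S$ is at most $\frac34$. This also fixes $\delta(n)$. The inequality then holds for every $t>0$, and therefore $S\le C|\Sigma|^{1/n}\gamma(M)$. Together with \eqref{e:Slow}, this is \eqref{e:isop}.
\end{proof}

\begin{remark}\label{rmk:open}{\rm
The method needs a graded Dirac bundle on which $\cK$ is almost non-negative and which has an almost parallel even section. On a spin manifold with $\Ric\ge0$, the spinor bundle has the first property but need not have the second when the volume ratio is far from one. The full exterior algebra always has the second, but its Weitzenb\"ock term involves the whole curvature tensor. We do not know whether \eqref{e:MS} holds for hypersurfaces of every complete manifold with $\Ric\ge0$ and $\AVR>0$.}
\end{remark}

\begin{thebibliography}{IPRV25}

\bibitem[All72]{All} W.~K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. (2) \textbf{95} (1972), 417--491.

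\bibitem[BFM24]{BFM} L. Benatti, M. Fogagnolo and L. Mazzieri, \emph{Minkowski inequality on complete Riemannian manifolds with nonnegative Ricci curvature}, Anal. PDE \textbf{17} (2024).

\bibitem[Bre21]{Br1} S. Brendle, \emph{The isoperimetric inequality for a minimal submanifold in Euclidean space}, J. Amer. Math. Soc. \textbf{34} (2021), 595--603.

\bibitem[Bre23]{Br2} S. Brendle, \emph{Sobolev inequalities in manifolds with nonnegative curvature}, Comm. Pure Appl. Math. \textbf{76} (2023), 2192--2218.

\bibitem[Bus82]{Bu} P. Buser, \emph{A note on the isoperimetric constant}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{15} (1982), 213--230.

\bibitem[CC96]{CC} J. Cheeger and T.~H. Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. (2) \textbf{144} (1996), 189--237.

\bibitem[CJN21]{CJN} J. Cheeger, W. Jiang and A. Naber, \emph{Rectifiability of singular sets of noncollapsed limit spaces with Ricci curvature bounded below}, Ann. of Math. (2) \textbf{193} (2021), 407--538.

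\bibitem[Col97]{Co} T.~H. Colding, \emph{Ricci curvature and volume convergence}, Ann. of Math. (2) \textbf{145} (1997), 477--501.

\bibitem[Den26]{De} Q. Deng, \emph{An $L^2$ Michael--Simon inequality in manifolds with nonnegative Ricci curvature}, arXiv:2612.02235.

\bibitem[Din21]{Di} Q. Ding, \emph{Poincar\'e inequality on minimal graphs over manifolds and applications}, arXiv preprint, 2021.

\bibitem[DLL24]{DLL} Y. Dong, H. Lin and L. Lu, \emph{Sobolev inequalities in manifolds with asymptotically nonnegative curvature}, Calc. Var. Partial Differential Equations \textbf{63} (2024).

\bibitem[HS74]{HS} D. Hoffman and J. Spruck, \emph{Sobolev and isoperimetric inequalities for Riemannian submanifolds}, Comm. Pure Appl. Math. \textbf{27} (1974), 715--727.

\bibitem[IPRV25]{IPRV} D. Impera, S. Pigola, M. Rimoldi and G. Veronelli, \emph{Isoperimetric and Michael-Simon inequalities on manifolds with asymptotically nonnegative curvature}, arXiv preprint, 2025.

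\bibitem[KLR26]{KLR} K.-K. Kwong, J. Lee and F. Ricci, \emph{Jacobian estimates and geometric inequalities under intermediate Ricci curvature}, arXiv:2609.13690.

\bibitem[LM89]{LM} H.~B. Lawson and M.-L. Michelsohn, \emph{Spin geometry}, Princeton University Press, 1989.

\bibitem[MS73]{MS} J.~H. Michael and L.~M. Simon, \emph{Sobolev and mean-value inequalities on generalized submanifolds of $\mathbb R^n$}, Comm. Pure Appl. Math. \textbf{26} (1973), 361--379.

\bibitem[MW24]{MW} H. Ma and J. Wu, \emph{Sobolev inequalities in manifolds with nonnegative intermediate Ricci curvature}, J. Geom. Anal. \textbf{34} (2024).

\bibitem[Wan24]{Wa} K.-H. Wang, \emph{Optimal transport approach to Michael--Simon--Sobolev inequalities in manifolds with intermediate Ricci curvature lower bounds}, Ann. Global Anal. Geom. \textbf{65} (2024).

\bibitem[Wit81]{Wi} E. Witten, \emph{A new proof of the positive energy theorem}, Comm. Math. Phys. \textbf{80} (1981), 381--402.

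\bibitem[Yau76]{Ya} S.-T. Yau, \emph{Some function-theoretic properties of complete Riemannian manifold and their applications to geometry}, Indiana Univ. Math. J. \textbf{25} (1976), 659--670.

\end{thebibliography}

\end{document}
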